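# Weighted Matching in $\varepsilon^{-1/2}\,\mathrm{polylog}\,n$ Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a $(1-\varepsilon)$-approximate maximum weight matching of a general graph in $\varepsilon^{-1/2}\,\mathrm{polylog}\,n$ semi-streaming passes, or in as many rounds of massively parallel computation (MPC) with near-linear memory. Earlier bounds with polylogarithmic dependence on $n$ were at least linear in $1/\varepsilon$, even for unweighted bipartite graphs. We also improve the best $n$-independent pass bound from $O(\varepsilon^{-2}\log(1/\varepsilon))$ to $O(\varepsilon^{-2})$.

## 1. Introduction

The input is a simple graph $G=(V,E)$ on $n$ vertices with positive integer weights $w_e\le n^{O(1)}$. Throughout, $\mathrm{poly}$ stands for $(\varepsilon^{-1}\log n)^{O(1)}$. A streaming algorithm makes passes over the edges, in arbitrary order, using $n\cdot\mathrm{poly}$ bits. An MPC algorithm uses $O(1+|E|/n)$ machines with $n\cdot\mathrm{poly}$ bits each.

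Gamlath, Kale, Mitrović and Svensson [GKMS, Theorem 1.2] showed that a $(1-\varepsilon)$-approximate maximum weight matching can be found in $O_\varepsilon(1)$ passes or $O_\varepsilon(\log\log n)$ rounds, with $O_\varepsilon(n\,\mathrm{polylog}\,n)$ memory. Their pass bound and the best later ones are as follows.

| Passes | Graphs | Source |
|---|---|---|
| $\varepsilon^{-O(1/\varepsilon^2)}$ | weighted, general | [GKMS] |
| $O(\varepsilon^{-2})$ | bipartite | Assadi–Liu–Tarjan [ALT]; weighted in [BCD+] |
| $O(\varepsilon^{-2})$ | unweighted, general | Terao [T]; Chen [C] |
| $O(\varepsilon^{-2}\log(1/\varepsilon))$ | weighted, general | Chen [C]; also announced in [T] |
| $O(\varepsilon^{-1}\log n/\log\log n)$ | weighted, general | Ahn–Guha [AG]; Assadi [A] |

The last bound also holds in MPC. In that model $O(\varepsilon^{-2}\log\log n)$ rounds are known for unweighted bipartite graphs [ALT], and [T] announces an MPC version of its method. The best streaming lower bound is $\Omega(\log(1/\varepsilon))$ passes [LB]. The random-order theorem of [GKMS] has been superseded by [FHM] and is not our subject.

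We prove two new bounds for weighted general graphs. Put $\ell=\log(\varepsilon^{-1}\log n)$.

**Theorem 1.** A $(1-\varepsilon)$-approximate maximum weight matching can be computed with high probability in
$$O\big(\varepsilon^{-1/2}\,(\log n)^{3/2}\,\ell^{3}\big)$$
passes, and in the same number of MPC rounds.

**Theorem 2.** Such a matching can also be computed deterministically in $O(\varepsilon^{-2})$ passes, and with high probability in $O(\varepsilon^{-2}\log\log n)$ MPC rounds.

To our knowledge, Theorem 1 is the first bound of the form $\varepsilon^{-1+\Omega(1)}\mathrm{polylog}\,n$, even for unweighted bipartite graphs. Theorem 2 settles the weighted case of [A, Open Question 2], which [C] settled up to a logarithmic factor. Together they improve the best known pass bound for all $\varepsilon$ outside the window $\varepsilon=(\log\log n)^{\pm O(1)}/\log n$.

Our memory bounds hide larger polynomials than those of [A, C]. We also do not bound running time. The work between passes consists of polynomial-size convex programs, which we solve by exhaustive search to stay within memory, as in [T].

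**Idea of Theorem 1.** We follow a central path of vertex prices in roughly $1/\eta$ steps. In each step prices move by $O(\eta)$, and a constraint whose multiplier would more than double is relaxed instead. This makes a step computable from one sample of the edges.

The difficulty is to bound the relaxations, because an edge with a negligible multiplier is not sampled and may suddenly be violated. We add correlation matrices to the barrier and regularize them by von Neumann entropy. The energy of a step then controls the price movement across *all* nearly tight edges that we have not stored, sampled or not. Up to logarithmic factors, the total energy is $\eta$ per vertex and each unit of energy causes $\eta$ relaxation. Hence $\eta\approx\sqrt\varepsilon$ suffices.

Trading longer steps for perturbations of the instance is inspired by interior point methods for maximum flow [M, KLS]. The entropy term resembles the potential of [KKOV]. Sampling edges by their multipliers follows [AG, A]. We handle odd sets with the budget function of [T], and Theorem 2 is Terao's scheme in a norm suited to weights.

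## 2. Preliminaries

Let $\nu(H,w)$ be the maximum weight of a matching in $H$, and let $\mathrm{OPT}=\nu(G,w)$. For a vertex vector $y$ and an edge $e=uv$, write $y(e)=y_u+y_v$. We say $y\ge0$ *covers* $e$ if $y(e)\ge w_e$. The weight function $e\mapsto w_e-y(e)$ is denoted $w-y$.

It suffices to achieve ratio $1-O(\varepsilon)$. We assume $1/\varepsilon$ is an integer larger than a suitable constant. We also assume $\varepsilon\ge n^{-O(1)}$, since for $\varepsilon<1/n$ the whole graph fits in memory.

**Greedy primitives.** A maximal matching takes one pass, or $O(\log\log n)$ MPC rounds with high probability [BHH]. Following [CS], compute in parallel for each $i\ge0$ a maximal matching $M_i$ among the edges of weight at least $2^i$. Then $\varphi_v=\sum_{i:\,v\in V(M_i)}2^{i+1}$ covers every edge.

Merging the $M_i$ greedily, largest $i$ first, gives a matching with at least $|M_i|/2$ edges of weight at least $2^i$, for every $i$. Its weight is at least $\sum_i2^{i-2}|M_i|=\frac1{16}\sum_v\varphi_v$. So it is a $1/16$-approximation, and $\sum_v\varphi_v\le16\,\mathrm{OPT}$.

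**Lemma 3** (standard; cf. [AG, T])**.** For every weighted simple graph $H$ there is $y^\circ\ge0$ such that $r_e=(w_e-y^\circ(e))^+$ satisfies
$$\sum_vy^\circ_v+\nu(H,r)\le(1+\varepsilon)\nu(H,w),\qquad \sum_{e\in H}r_e\le\nu(H,w)/\varepsilon .$$

*Proof.* By Edmonds' theorem [E] there are $y_v\ge0$, and $z_B\ge0$ for odd vertex sets $B$, with $y(e)+\sum_{B\supseteq e}z_B\ge w_e$ on $H$ and $\sum_v y_v+\sum_B z_B(|B|-1)/2=\nu(H,w)$.

For each $B$ with $|B|>1/\varepsilon$, add $z_B/2$ to every vertex of $B$ and delete $B$. Call the resulting vertex vector $y^\circ$. The cost grows by a factor of at most $1+\varepsilon$, and $r_e\le\sum_{B\supseteq e}z_B$ over the remaining sets. A remaining $B$ contains at most $(|B|-1)/2$ edges of any matching, and at most $\varepsilon^{-1}(|B|-1)/2$ edges in all. ∎

**Lemma 4.** For a bounded random Hermitian matrix $Z\succeq0$ with mean $\bar Z$,
$$\mathbb E\operatorname{Tr}Z\ln Z-\operatorname{Tr}\bar Z\ln\bar Z\ \ge\ \mathbb E\big\|\sqrt Z-\mathbb E\sqrt Z\big\|_F^2 .$$

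*Proof.* For scalars, $\ln\sqrt{b/a}\le\sqrt{b/a}-1$ gives $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. Sum this over pairs of eigenvalues of $Z$ and $\bar Z$, weighted by the squared overlaps of their eigenvectors. This gives
$$\operatorname{Tr}(Z\ln Z-Z\ln\bar Z-Z+\bar Z)\ge\|\sqrt Z-\sqrt{\bar Z}\|_F^2 .$$
Take expectations and use that the mean minimizes expected squared distance. ∎

## 3. Proof of Theorem 2

Let $I_0=(0,1]$ and $I_i=(2^{i-1},2^i]$, for enough $i$ to contain all weights. We use vectors $z$ with coordinates $z_{v,i}\in[0,1]$ and inner product $\langle z,z'\rangle=\sum_{v,i}|I_i|z_{v,i}z'_{v,i}$. Note that $\|z\|^2\le\langle\mathbf 1,z\rangle$.

For $e=uv$ with $w_e\in I_i$, let $a_e$ be the indicator vector of $\{u,v\}\times\{0,\dots,i\}$. Then $\|a_e\|^2\le4w_e$. The vectors $a_e$ of a matching have disjoint supports. Define
$$r_e(z)=(w_e-\langle a_e,z\rangle)^+,\qquad \Psi_H(z)=\|z\|^2+\varepsilon\sum_{e\in H}r_e(z),$$
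$$\mathcal K_H=\{z:\ \langle\mathbf 1,z\rangle+\nu(H,r(z))\le U\}.$$

**Algorithm.** Run the following in parallel for all powers $U$ of $1+\varepsilon$ in $[1/2,\,n\max_e w_e]$. Start with $H=\emptyset$ and repeat $3/\varepsilon^2$ times, stopping if $\mathcal K_H$ is empty:

1. Let $z$ minimize $\Psi_H$ over the convex set $\mathcal K_H$.
2. Find a $1/16$-approximate maximum $r(z)$-weight matching $Q$ among the edges outside $H$ with $r_e(z)>0$. Add $Q$ to $H$.

Output a maximum weight matching of the stored edges.

**Analysis.** Take the largest $U\le(1-32\varepsilon)\mathrm{OPT}$. Suppose its final $H$ has $\nu(H,w)\le U/(1+\varepsilon)$.

For any intermediate $H$, take $y^\circ$ and $r_e$ from Lemma 3, and let $z^\circ_{v,i}$ be the fraction of $I_i$ lying below $y^\circ_v$. If $w_e\in I_i$, then $\langle a_e,z^\circ\rangle=\min(y^\circ_u,2^i)+\min(y^\circ_v,2^i)$, so $r_e(z^\circ)\le r_e$. Hence $z^\circ\in\mathcal K_H$ and $\min_{\mathcal K_H}\Psi_H\le2U$.

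In each iteration, an optimal matching $M^*$ satisfies $\mathrm{OPT}\le U+\sum_{e\in M^*\setminus H}r_e(z)$. Thus $\sum_{e\in Q}r_e(z)\ge2\varepsilon\,\mathrm{OPT}$. Also $\|\sum_{e\in Q}a_e\|^2\le4\,\mathrm{OPT}$. The next minimizer $z'$ lies in $\mathcal K_H$, so strong convexity gives
$$\Psi_{H\cup Q}(z')\ge\Psi_H(z)+\|z'-z\|^2+2\varepsilon^2\mathrm{OPT}-2\varepsilon\sqrt{\mathrm{OPT}}\,\|z'-z\|\ge\Psi_H(z)+\varepsilon^2\mathrm{OPT}.$$
After $3/\varepsilon^2$ iterations this contradicts the bound $2U$. Therefore $\nu(H,w)\ge(1-O(\varepsilon))\mathrm{OPT}$.

Each iteration costs one pass or $O(\log\log n)$ rounds. For finite precision, note that the function defining $\mathcal K_H$ equals $\max_M[w(M)+\langle\mathbf 1-\sum_{e\in M}a_e,z\rangle]$ over matchings $M\subseteq H$. So rounding $z$ down preserves feasibility, and searching a grid of mesh $n^{-c}$, for a large constant $c$, changes the gain per iteration negligibly. ∎

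## 4. An additive approximation

**Proposition 5.** Suppose we know $p_v\ge0$ with $w_{uv}\le\min(p_u,p_v)$ for every edge, and let $P=\sum_vp_v$. The weights need not be integers. In $O(\varepsilon^{-1/2}(\ell\log n)^{3/2})$ passes or rounds one can find, with high probability, an edge set $H^+$ and a vector $Y\ge0$ covering every edge outside $H^+$, such that
$$\sum_vY_v+\nu(H^+,w-Y)\le\nu(H^+,w)+O(\varepsilon P).$$

The left side is at least $\mathrm{OPT}$. So $H^+$ contains a matching of weight $\mathrm{OPT}-O(\varepsilon P)$.

### 4.1 Setup

**Ports.** Ignore edges lighter than $\varepsilon P/n$. Adding $\varepsilon P/n$ to every $Y_v$ covers them.

For each vertex $v$ and each power of two $m\in[\varepsilon P/n,\,2p_v]$, create a left and a right *port* of $v$, each of *mass* $m$. Ports of equal mass form a *class*. There are $O(\log n)$ classes, and the total mass is at most $8P$.

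For an edge $e=uv$ with $u<v$, let $m_e$ be the power of two in $[w_e,2w_e)$. The edge joins the left port $a$ of $u$ and the right port $b$ of $v$ of mass $m_e$, and we write $e=ab$. For vectors indexed by ports, put
$$y(e)=y_a+y_b,\qquad\langle\lambda,y\rangle=\sum_am_a\lambda_ay_a,\qquad\|\lambda\|_1=\sum_am_a|\lambda_a|.$$

**Parameters.** For a large constant $C$, set
$$q=\lceil C\log n\rceil,\quad\tau=2^{-q},\quad\zeta=\frac{10^{-5}}{q},\quad\eta=10^{-6}\sqrt{\frac{\varepsilon}{q^3\ell}},$$
$$\delta=4\eta,\qquad\sigma_j=2^j\eta^2,\qquad\kappa=\frac{\varepsilon^2\sigma_0^2}{100}.$$
Let $J$ be the least index with $\sigma_J\ge\delta/\zeta$. Then $J=O(\ell)$ and $\sigma_J\le2\delta/\zeta\le1$. Choose $C$ so that $\tau\le\min(\kappa,1/n)$.

**Domain.** Let $\mathcal D$ be the set of pairs $(y,X)$ with $y\in[0,1]^{\rm ports}$ and $X=(X^0,\dots,X^J)$. Each $X^j$ is a real positive semidefinite matrix indexed by ports, with unit diagonal, and block diagonal with respect to the classes. For $e=ab$ write $X_e=(X^j_{ab})_{j\le J}$. Define the convex function
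$$S(X)=\sum_j\sum_am_a\,(X^j\ln X^j)_{aa}.$$
The eigenvalues of each block have mean $1$ and are at most $2n$. Hence
$$0\le S(X)\le S^*:=8P(J+1)\ln(2n)=O(q\ell P).$$

**Edge penalty.** Let $\theta(h)$ equal $0$ for $h\le-1/4$, equal $(1+4h)^q$ on $[-1/4,0]$, and equal $1$ for $h\ge0$. For a slack $s\ge-1$ and $t\in[-1,1]^{J+1}$, put
$$u_j=(2-s/\sigma_j)^+,\qquad h_j=u_j^2-\tfrac72-t_j,\qquad F(s,t)=\kappa\sum_j\int_{-\infty}^{h_j}\theta .$$
The function $F$ is nonnegative, convex and continuously differentiable. Write
$$\omega_j=-\frac{\partial F}{\partial t_j}=\kappa\theta(h_j),\qquad x=-\frac{\partial F}{\partial s}=\sum_j\frac{2u_j\omega_j}{\sigma_j}.$$
We call $x$ the *force*. It is nonincreasing in $s$. Call $(s,t)$ *saturated* if some $h_j\ge0$. The following facts follow from the definitions.

* **(F1)** If $\omega_j>0$, then $u_j>3/2$, that is, $s<\sigma_j/2$. Hence $x\ge3\sum_j\omega_j/\sigma_j\ge\sum_j\omega_j$.
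* **(F2)** $F(s,t)=0$ for $s\ge1/2$, and $F(s,\mathbf 1)=0$ for $s\ge0$. Always $x\le8\kappa/\sigma_0^2$, so $2x+\tau\le\varepsilon^2$.
* **(F3)** $\ln(\theta+\tau)$ is $8q$-Lipschitz. Indeed, $\theta'\le8q\theta$ if $1+4h\ge1/2$, and $\theta'\le8q\tau$ otherwise.
* **(F4)** At a saturated point, $x\ge\kappa$. At an unsaturated point, all $u_j<3$, so $x\le12\kappa/\sigma_0$; moreover $t_j>1/4$ for every $j$ with $s\le\sigma_j/16$.

### 4.2 The algorithm

A *state* consists of:

* a point $(y,X)\in\mathcal D$, a number $\mu>0$ and a port vector $\lambda$;
* a threshold $b_e\le w_e/m_e$ for each edge, represented implicitly;
* a stored edge set $H$, with a number $\beta_e\le w_e/m_e$ for each $e\in H$.

The slack of $e$ is $s_e=y(e)-b_e$. The quantities $x_e$ and $\omega_e=(\omega_{e,j})_j$, and saturation of $e$, refer to the point $(s_e,X_e)$. Put $c_e=2x_e+\tau$.

The state defines two convex functions:
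$$g(\tilde y)=\sum_v\max_{a\text{ port of }v}m_a\tilde y_a+\max_{M\subseteq H}\sum_{e\in M}m_e\big(\beta_e-\tilde y(e)\big),$$
$$\Phi(\tilde y,\tilde X)=g(\tilde y)+\sum_em_eF\big(\tilde y(e)-b_e,\tilde X_e\big)+\mu\big(S(\tilde X)+\langle\lambda,\tilde y\rangle\big).$$
Here $M$ ranges over matchings of the original graph, and a maximum over no ports is $0$.

Initially $y=\mathbf 1$, $X^j=I$, $\mu=1$, $\lambda=-\mathbf 1$, $b_e=w_e/m_e$ and $H=\emptyset$. This point minimizes $\Phi$: both $F$ and $S$ vanish there, and $g(\tilde y)-\langle\mathbf 1,\tilde y\rangle$ is nonincreasing.

We perform $K=\lceil\eta^{-1}\ln(S^*/(\varepsilon P))\rceil=O(\varepsilon^{-1/2}(q\ell)^{3/2})$ steps. Primes denote the state after a step, and $\Delta=y'-y$. Each step has three parts.

1. **Read the edges.** Add each saturated edge $e\notin H$ to $H$, with $\beta_e=\min(w_e/m_e,\,y(e))$. The new function $g'$ satisfies
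$$g'\ge g,\qquad g'(y)=g(y).\tag{1}$$
Sample each edge independently with probability $\pi_e=\min(1,\Gamma c_e)$, where $\Gamma\ge\varepsilon^{-2}$ is a sufficiently large $\mathrm{poly}$.

2. **Solve.** Put $\mu'=(1-\eta)\mu$ and $F_e(s,t)=\min_{d\ge0}[F(s+d,t)+c_ed]$. Let
$$Q(\tilde y,\tilde X)=g'(\tilde y)+\sum_em_eF_e\big(\tilde y(e)-b_e,\tilde X_e\big)+\mu'\big(S(\tilde X)+\langle\lambda,\tilde y\rangle\big).$$
Define $\hat Q$ in the same way, but sum only over sampled edges, with $m_e/\pi_e$ in place of $m_e$. Let $(y',X')$ minimize $\hat Q$ on $\mathcal D$ subject to $\|y'-y\|_\infty\le\delta$.

   The box constraints are strictly feasible at $y$. So Lagrange duality gives $\lambda'$ such that
$$(y',X')\text{ minimizes }\hat Q+\mu'\langle\lambda'-\lambda,\cdot\rangle\text{ on all of }\mathcal D,\qquad\langle\lambda'-\lambda,\Delta\rangle=\delta\|\lambda'-\lambda\|_1.\tag{2}$$

3. **Relax.** For every edge, let $d_e$ be the least $d\ge0$ for which the force at $(s_e+\Delta(e)+d,\,X'_e)$ is at most $c_e$. This $d$ attains the minimum defining $F_e$. Set $b'_e=b_e-d_e$. Then
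$$s'_e=s_e+\Delta(e)+d_e,\qquad x'_e\le c_e,\qquad x'_e=c_e\ \text{ if }d_e>0.\tag{3}$$

**Invariant.** Let $L$ be $\Phi$ with the edge penalties linearized at the current point:
$$L(\tilde y,\tilde X)=g(\tilde y)-\sum_em_e\big(x_e\tilde y(e)+\omega_e\cdot\tilde X_e\big)+\mu\big(S(\tilde X)+\langle\lambda,\tilde y\rangle\big).$$
Put $\gamma=\eta(1-\eta)^K/K=1/\mathrm{poly}$. We will show that every state satisfies
$$L(\tilde y,\tilde X)\ge L(y,X)-\gamma P\qquad\text{for all }(\tilde y,\tilde X)\in\mathcal D.\tag{I}$$
The initial state does, since all forces vanish there. Note that $\gamma P/\mu$, summed over all steps, is at most $\eta P$.

### 4.3 The total energy is small

Let $R^j=\sqrt{X^j}$. Its rows $R^j_a$ are unit vectors. The *energy* of a step is
$$\mathcal E=\frac1\mu\sum_{e,j}m_e\omega_{e,j}\min\Big(1,\frac{\Delta(e)^2}{\sigma_j^2}\Big)+D+\delta\|\lambda'-\lambda\|_1,\qquad D=\sum_{a,j}m_a\|R'^j_a-R^j_a\|_2^2 .$$

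**Lemma 6.** Suppose (I) holds in states $0,\dots,k$. Then the first $k$ steps have total energy $O(\eta S^*)$. In state $k$ we have $\|\lambda\|_1=O(S^*)$ and $\sum_em_ec_e=O(S^*)$.

*Proof.* Consider one step and put $\bar X=(X+X')/2$. Lemma 4, applied to each block, gives $S(\bar X)\le\frac12(S(X)+S(X'))-D/4$.

Add three inequalities: the old invariant at $(y',X)$, twice the old invariant at $(y,\bar X)$, and the new invariant at $(y,X)$. Using (1) and (2), we get
$$\sum_em_eT_e+\frac\mu2D+\mu'\delta\|\lambda'-\lambda\|_1\le\eta\mu\big(S(X')-S(X)+\langle\lambda,\Delta\rangle\big)+4\gamma P,\tag{4}$$
where $T_e=(x_e-x'_e)\Delta(e)+(\omega_e-\omega'_e)\cdot(X'_e-X_e)$.

Fix an edge and drop its index. Let
$$B_j(s',s)=u_j(s')^2-u_j(s)^2+2u_j(s)(s'-s)/\sigma_j\ \ge0$$
be the Bregman divergence of $u_j^2$. Substituting $\Delta(e)=s'-s-d$ and expanding gives
$$T=(x'-x)d+\sum_j\Big[(\omega'_j-\omega_j)(h'_j-h_j)+\omega_jB_j(s',s)+\omega'_jB_j(s,s')\Big].$$
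Every term is nonnegative, by (3) and monotonicity of $\theta$. We keep two of them.

* By (3) and (F1), $(x'-x)d\ge xd\ge\sum_j\omega_j\min(1,d^2/\sigma_j^2)$.
* Suppose $\omega_j>0$. Then $B_j(s',s)=(s'-s)^2/\sigma_j^2$ if $s'\le2\sigma_j$, and $B_j(s',s)\ge u_j^2\ge1$ otherwise.

Hence $T\ge\frac12\sum_j\omega_j\min(1,\Delta(e)^2/\sigma_j^2)$, and (4) yields
$$\mathcal E/2\le\eta\big(S(X')-S(X)+\langle\lambda,\Delta\rangle\big)+4\gamma P/\mu .$$

Sum this over the steps. The $S$ terms telescope. With subscripts denoting states, summation by parts gives
$$\sum_{i<k}\langle\lambda_i,y_{i+1}-y_i\rangle=\langle\lambda_0,y_k-y_0\rangle+\sum_{0<i<k}\langle\lambda_i-\lambda_{i-1},y_k-y_i\rangle\le8P+\frac1\delta\sum\mathcal E .$$
Since $\eta/\delta=1/4$, we obtain $\sum\mathcal E\le4\eta(S^*+12P)$. It follows that $\|\lambda_k\|_1\le8P+\sum\mathcal E/\delta=O(S^*)$.

Finally, $x_e>0$ implies $y(e)\le3/2$ by (F1). So (I) at $(\mathbf 1,X)$ gives
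$$\tfrac12\sum_em_ex_e\le g(\mathbf 1)+\|\lambda\|_1+\gamma P=O(S^*).$$
Also $\tau\sum_em_e\le8P$, because each port meets at most $n$ edges. ∎

### 4.4 One sample suffices for a step

**Lemma 7.** If (I) holds in states $0,\dots,k$, then with high probability it holds in state $k+1$.

*Proof.* We first show that for any prescribed $\gamma_0=1/\mathrm{poly}$, a large enough $\Gamma=\mathrm{poly}$ gives $|Q-\hat Q|\le\gamma_0P$ on all of $\mathcal D$.

The convex function $F_e$ has subgradient $-(x,\omega)$, evaluated at the optimal $d$, where $\sum_j\omega_j\le x\le c_e$. So $F_e$ is $2c_e$-Lipschitz in the maximum norm. By (F2), $0\le F_e\le2c_e$.

Fix a class of mass $m$ and put $N=P/m\ge1/2$. The class has at most $8N$ ports. By Lemma 6, its edges satisfy $\sum c_e\le N\cdot\mathrm{poly}$.

By the Johnson–Lindenstrauss lemma, each block of $X^j$ is entrywise within $\gamma_1$ of a Gram matrix of bounded vectors in dimension $O(\gamma_1^{-2}\log n)$. Rounding these vectors shows that, for $\gamma_1=1/\mathrm{poly}$, the restriction of $\mathcal D$ to the class has an $O(\gamma_1)$-net in the maximum norm of size $\exp(N\cdot\mathrm{poly})$.

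At a fixed net point, the sampled sum of $F_e/\pi_e$ has mean at most $N\cdot\mathrm{poly}$. Its random terms are independent and at most $2/\Gamma$. By Bernstein's inequality, it deviates from its mean by $\gamma_1N$ with probability at most $2\exp(-\Gamma N/\mathrm{poly})$. The same holds for the sampled sum of $c_e/\pi_e$, which controls the Lipschitz constant of the sampled function. Choose $\gamma_1$ small and then $\Gamma$ large. A union bound over the net and the classes proves the claim.

By (2), the point $z'=(y',X')$ therefore minimizes $Q+\mu'\langle\lambda'-\lambda,\cdot\rangle$ up to $2\gamma_0P$. This function is at most $\Phi'+\sum_em_ec_ed_e$ everywhere, with equality at $z'$. So $z'$ also minimizes $\Phi'$ up to $2\gamma_0P$.

Now take $\tilde z\in\mathcal D$ and put $z_\alpha=z'+\alpha(\tilde z-z')$. Moving from $z'$ to $z_\alpha$ changes each $u_j$ and $h_j$ by at most $\alpha\cdot\mathrm{poly}$. For small enough $\alpha=1/\mathrm{poly}$, facts (F1), (F3) and (3) show that the gradient of the penalty of $e$ changes by at most $\alpha c_e\cdot\mathrm{poly}$. Convexity and $\sum_em_ec_e=O(S^*)$ then give
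$$-2\gamma_0P\le\Phi'(z_\alpha)-\Phi'(z')\le\alpha\big(L'(\tilde z)-L'(z')\big)+\alpha^2P\cdot\mathrm{poly}.$$
Choose $\alpha$ with $\alpha\cdot\mathrm{poly}\le\gamma/2$, and put $\gamma_0=\alpha\gamma/4$. This gives (I). ∎

By induction, (I) holds in all states with high probability. We assume this from now on.

### 4.5 Energy controls the relaxations

Fix a step. The next lemma applies to every edge, however small its force.

**Lemma 8.** There are numbers $\rho_a\ge0$ with $\sum_am_a\rho_a^2\le\mathcal E+\gamma P/\mu$ such that, for every edge $e=ab$ and every $j$,
$$|X'^j_{ab}-X^j_{ab}|\le\rho_a+\rho_b,\qquad X^j_{ab}\sqrt{1-\exp(-\Delta(e)^2/\sigma_j^2)}\le\rho_a+\rho_b .$$

*Proof.* Put $f_a=\Delta_a$ on left ports and $f_a=-\Delta_a$ on right ports, so that $\Delta(e)=f_a-f_b$. Define
$$W^j_{ac}=\exp\big(-(f_a-f_c)^2/(2\sigma_j^2)\big),\qquad\operatorname{dist}_j(a,c)=\sqrt{1-(W^j_{ac})^2}.$$
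The Gaussian kernel $(W^j_{ac})^2$ is a Gram matrix of unit vectors. So $\operatorname{dist}_j$ satisfies the triangle inequality.

Let $\chi$ be a standard Gaussian, and let $U$ be the diagonal unitary matrix with entries $\exp(\mathrm i\chi f_a/\sigma_j)$. The mean of $UX^jU^*$ is the entrywise product $\tilde X^j=X^j\circ W^j$, so $(y,\tilde X)\in\mathcal D$.

Conjugation by $U$ preserves the spectrum of each block. The square root of $UX^jU^*$ is $UR^jU^*$, whose $(a,c)$ entry has variance $(R^j_{ac})^2\operatorname{dist}_j(a,c)^2$. Lemma 4, followed by (I) at $(y,\tilde X)$, gives
$$\sum_{j,a,c}m_a(R^j_{ac})^2\operatorname{dist}_j(a,c)^2\le S(X)-S(\tilde X)\le\frac1\mu\sum_{e=ab}\sum_jm_e\omega_{e,j}(1-W^j_{ab})+\frac{\gamma P}{\mu}.$$
Define
$$\rho_a^2=\sum_j\|R'^j_a-R^j_a\|_2^2+\sum_{j,c}(R^j_{ac})^2\operatorname{dist}_j(a,c)^2 .$$
Since $1-W^j_{ab}\le\min(1,\Delta(e)^2/\sigma_j^2)$, the bound on $\sum_am_a\rho_a^2$ follows.

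The first edge inequality holds because $X^j_{ab}=R^j_a\cdot R^j_b$ and all rows are unit vectors. For the second, the triangle and Cauchy–Schwarz inequalities give
$$X^j_{ab}\operatorname{dist}_j(a,b)\le\sum_c|R^j_{ac}||R^j_{bc}|\big(\operatorname{dist}_j(a,c)+\operatorname{dist}_j(b,c)\big)\le\rho_a+\rho_b.\qquad∎$$

**Lemma 9.** If $e=ab$ is unsaturated before the step, then $d_e\le8\delta\zeta^{-2}(\rho_a^2+\rho_b^2)$ and $s'_e\ge-11\sigma_0$.

*Proof.* Write $\rho=\rho_a+\rho_b$ and $s=s_e$.

*Case $\rho\le\zeta$.* We show that $d_e=0$. First we claim that
$$|\Delta(e)|\le256\,\zeta\max(s,\sigma_0).\tag{5}$$
If $s>\sigma_J/16$, then $|\Delta(e)|\le2\delta\le2\zeta\sigma_J\le32\zeta s$. Otherwise take the least $j$ with $s\le\sigma_j/16$, so that $\sigma_j\le32\max(s,\sigma_0)$. By (F4), $X^j_{ab}>1/4$. Lemma 8 and the inequality $\sqrt{1-\exp(-z^2)}\ge\min(|z|,1)/2$ give $|\Delta(e)|\le8\zeta\sigma_j$. This proves (5).

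Now consider the force at $(s+\Delta(e),X'_e)$, one scale at a time.

* If $\sigma_j<s$, then $s+\Delta(e)>\sigma_j/2$ by (5). This scale contributes nothing.
* If $\sigma_j\ge s$, then $u_j$ changes by at most $256\zeta$. Since $u_j<3$, the value $h_j$ changes by at most $1800\zeta$. By (F3), the new $\omega_j$ is at most $\frac32\omega_j+\kappa\tau$. The new $u_j$ is at most $4$, and at most $\frac43u_j$ if $\omega_j>0$.

So the force is at most $2x_e+16\kappa\tau/\sigma_0\le c_e$, and $d_e=0$.

*Case $\rho>\zeta$.* Compare the point $(s+\sigma_J\rho,X'_e)$ with $(s,X_e)$. Suppose $\omega_j>0$ at the former point. Then $u_j$ exceeds $3/2$ there and has decreased by at least $\rho$. So $u_j^2$ has decreased by at least $3\rho$, while $t_j$ has changed by at most $\rho$. Thus neither $u_j$ nor $h_j$ has increased, and the force at that point is at most $x_e$. Consequently
$$d_e\le|\Delta(e)|+\sigma_J\rho\le2\delta+2\delta\rho/\zeta\le4\delta\rho^2/\zeta^2\le8\delta\zeta^{-2}(\rho_a^2+\rho_b^2).$$

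For the last assertion, (3) and (F4) give $x'_e\le c_e\le25\kappa/\sigma_0$. If $s'_e<-11\sigma_0$, then $u'_0>13$ and $\omega'_0=\kappa$. This would give $x'_e>26\kappa/\sigma_0$, a contradiction. ∎

### 4.6 The output

Let $y,g,H,\mu,\lambda$ refer to the final state. Let $H^+$ consist of $H$ and the last sample. Define
$$\xi_a=6\sigma_0+8\delta\zeta^{-2}\sum_{\rm steps}\rho_a^2,\qquad Y_v=\max_{a\text{ port of }v}m_ay_a+\sum_{a\text{ port of }v}m_a\xi_a .$$
By Lemmas 6 and 8,
$$\|\xi\|_1=O(\sigma_0P+\delta q^2\cdot\eta S^*)=O(\eta^2q^3\ell P)=O(\varepsilon P).$$

For an edge $e$, consider the state at which it is added to $H$, or the final state if it is never added. It is unsaturated in all earlier states. By Lemma 9, the prices of its two ports in that state sum to at least $w_e/m_e-\xi(e)$.

Hence $Y$ covers every edge outside $H$. For $e\in H$ we have $\beta_e\ge w_e/m_e-\xi(e)$, and so $w_e-Y(e)\le m_e(\beta_e-y(e))$. Therefore
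$$\sum_vY_v+\nu(H^+,w-Y)\le g(y)+O(\varepsilon P).\tag{6}$$

To bound $g(y)$, apply Lemma 3 to $H^+$, obtaining $y^\circ$ and $r$. For each port $a$ of $v$ put $y^*_a=\min(1,y^\circ_v/m_a)$. Let every block of $X^*$ be the all-ones matrix.

On $H^+$ we have $w_e-m_ey^*(e)\le r_e$, so $g(y^*)\le(1+\varepsilon)\nu(H^+,w)$. By (F2), a sampled edge contributes at most $(c_e/\pi_e)r_e\le\varepsilon^2r_e$ to $\hat Q(y^*,X^*)$. These contributions total at most $\varepsilon\,\nu(H^+,w)$.

Now use (2) for the last step, comparing with $(y^*,X^*)$. Since $F_e$ and $S$ are nonnegative,
$$g(y)\le(1+2\varepsilon)\nu(H^+,w)+\mu(S^*+\|\lambda\|_1)\le\nu(H^+,w)+O(\varepsilon P).$$
Here we used $\mu\le\varepsilon P/S^*$, Lemma 6, and $\nu(H^+,w)\le P$. Together with (6), this is the inequality of Proposition 5.

### 4.7 Implementation

**Stored edges.** Lemma 6 and $m_e\ge\varepsilon P/n$ give $\sum_ec_e\le n\cdot\mathrm{poly}$. So each sample has size $n\cdot\mathrm{poly}$ with high probability. By (F4), each step adds at most $\sum_ec_e/\kappa\le n\cdot\mathrm{poly}$ edges to $H$.

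**Stored matrices.** The minimizer $X'^j$ is positive definite, because $t\ln t$ has slope $-\infty$ at $0$ and $I$ is feasible. Stationarity then shows that $\ln X'^j$ is supported on the diagonal and the sampled edges. We store this sparse logarithm.

**Passes and rounds.** A streaming algorithm keeps all past pairs $(y,X)$. When an edge arrives, it recomputes $b_e$ by replaying the relaxations. Each step thus takes one pass.

In MPC, each machine keeps $b_e$ for its own edges. Sampled and saturated edges go to one machine, which solves and broadcasts $n\cdot\mathrm{poly}$ bits. As in [GKMS], the broadcast takes two rounds: distribute pieces of the message, then exchange them. Each step takes $O(1)$ rounds.

**Precision and workspace.** Every use of (2) tolerates an additive error $n^{-c}P$, for a large constant $c$. So $y'$, $\lambda'$ and $\ln X'^j$ can be rounded to $O(\log n)$ bits per entry, with the exponential rescaled to have unit diagonal.

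Edge quantities are defined exactly from the rounded data. Their recursion is $n^{O(1)}$-Lipschitz per step, so $O(K\log n)$ working bits suffice to evaluate them. The saturation test may err by $n^{-c}$, since the bounds in (F4) have slack.

A rounded solution and multiplier can be found and verified by exhaustive search over sparse descriptions. The matrix functions involved are approximated by polynomials of degree $n^{O(1)}$, whose entries are computable in polylogarithmic space. All work therefore fits in $n\cdot\mathrm{poly}$ bits. This proves Proposition 5. ∎

## 5. From additive to relative error

It remains to reduce to the case $P=O(\mathrm{OPT})$. Compute the cover $\varphi$ of Section 2, and put $|\varphi|=\sum_v\varphi_v\le16\,\mathrm{OPT}$.

### 5.1 Reaching $P\le\mathrm{poly}\cdot\mathrm{OPT}$

Split the edges into $R=O(\varepsilon^{-1}\log n)$ groups, with weights within a factor $1+\varepsilon$ in each group. For all groups in parallel, select:

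1. a maximal matching of the group, whose vertices we call *centers*;
2. a maximal set of group edges between centers and non-centers, with degree at most $k=R/\varepsilon$ at centers and at most $1$ at non-centers. The non-centers used are *leaves*.

The second selection is a maximal matching after copying each center $k$ times.

Let $p_v$ be $1+\varepsilon$ times the largest weight of a selected edge at $v$, or $0$ if there is none. Then $P=O(Rk\cdot\mathrm{OPT})$. Delete all edges with $w_{uv}>\min(p_u,p_v)$. No selected edge is deleted.

This loses only $O(\varepsilon)\mathrm{OPT}$. If an edge $uv$ of an optimal matching has $w_{uv}>p_v$, then by maximality $u$ is a center with $k$ leaves in the group of $uv$. Replace each such edge, independently, by the edge from $u$ to a random one of these leaves.

Each vertex is chosen as a leaf with probability at most $R/k=\varepsilon$. Discard every edge having an endpoint that another edge chose as its leaf. What remains is a matching, and each edge is discarded with probability at most $2\varepsilon$.

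### 5.2 Halving $P$

The next lemma is a weighted, approximate version of the crown reduction for vertex cover. Put $\varepsilon'=\varepsilon/\ell$.

**Lemma 10.** Suppose $\varphi$ covers $w$, $w_{uv}\le\min(p_u,p_v)$ for all edges, and $16|\varphi|\le P\le\mathrm{poly}\cdot|\varphi|$. One call to Proposition 5 with accuracy $\varepsilon'$, plus $O(1)$ passes or rounds, finds vertex vectors $h,p'\ge0$ such that $w'=w-h$ satisfies:

1. $w'_{uv}\le\min(p'_u,p'_v)$ for all edges, and $\sum_vp'_v\le P/2$.
2. Any matching $M'$ can be converted, using stored data only, into a matching $M$ with $w(M)\ge w'(M')+\sum_vh_v-O(\varepsilon'|\varphi|)$.

*Proof.* Let $k=\lfloor P/(8|\varphi|)\rfloor$. Build a bipartite graph with left side $V\times[k]$ and right side $V$. For each edge $uv$, in both orientations, join every $(u,i)$ to $v$ with weight $w_{uv}-3\varphi_v$, if this is positive.

These weights are bounded by $\varphi_u$ on the left and by $p_v$ on the right. The bounds sum to at most $2P$. The graph has $n\cdot\mathrm{poly}$ vertices and can be generated edge by edge.

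Apply Proposition 5. In a bipartite graph, the maximum matching weight equals the minimum cost of a cover (Egerváry's theorem). Adding to $Y$ a minimum cover of $(H^+,w-Y)$ gives a cover $Z$ of the whole bipartite graph. We also get a matching $A$ whose weight is within $O(\varepsilon'P)$ of the cost of $Z$. Put
$$p'_v=Z_v+3\varphi_v,\qquad h_u=\max_{v:\,uv\in E}(w_{uv}-p'_v)^+ .$$
Then $h_u\le\varphi_u$, and $h_u\le Z_{(u,i)}$ for every $i$. Moreover
$$w'_{uv}\le p'_v-h_v\quad\text{for every edge, in both orientations.}\tag{7}$$
The weight of $A$ is at most $k|\varphi|\le P/8$. So $\sum_vp'_v\le P/8+O(\varepsilon'P)+3P/16\le P/2$. This proves part 1.

For a copy $i$, let $f(u)$ be the partner of $(u,i)$ in $A$, if there is one. The partial map $f$ is injective. Define
$$\operatorname{loss}(u)=\begin{cases}h_u+p'_{f(u)}-w_{uf(u)}&\text{if $f(u)$ is defined,}\\ h_u&\text{otherwise.}\end{cases}$$
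Losses are nonnegative. Summed over all vertices and all copies, they are at most the cost of $Z$ minus the weight of $A$. Fix a copy whose total loss is $O(\varepsilon'P/k)=O(\varepsilon'|\varphi|)$. Undefine $f(u)$ whenever $w_{uf(u)}<p'_{f(u)}$, which only reduces the loss.

Call $uf(u)$ a *private* edge, *owned* by $u$. Such an edge has $p'_{f(u)}\le w_{uf(u)}\le(p'_u+p'_{f(u)})/3$. Hence $p'_{f(u)}\le p'_u/2$ and $p'_u>0$. In particular, no edge has two owners.

Let $w''$ equal $w'+\operatorname{loss}(u)$ on the private edge owned by $u$, and equal $w'$ elsewhere. For $v=f(u)$ we get $w''_{uv}=p'_v-h_v\ge\frac23p'_v$. By (7), this is at least the $w''$-weight of every non-private edge at $v$. The only other possible private edge at $v$ is the one owned by $v$. Its $w''$-weight is at most $p'_v/2$, which is strictly smaller.

Start from $M=M'$. While some owner $u$ is unmatched, insert $uf(u)$ and remove the edge at $f(u)$, if any. Each exchange lexicographically increases the pair consisting of $w''(M)$ and the number of private edges in $M$. So the process ends.

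At the end, every unmatched $u$ has $\operatorname{loss}(u)=h_u$. Therefore
$$w(M)\ge w''(M)+\sum_vh_v-\sum_u\operatorname{loss}(u)\ge w'(M')+\sum_vh_v-O(\varepsilon'|\varphi|).\qquad∎$$

### 5.3 Proof of Theorem 1

Apply Section 5.1. Then apply Lemma 10 repeatedly, dropping edges of nonpositive weight, until $P<16|\varphi|=O(\mathrm{OPT})$. Weights only decrease, so $\varphi$ remains a cover. This takes $O(\ell)$ applications.

Proposition 5 now solves the last instance with additive error $O(\varepsilon\,\mathrm{OPT})$. Convert its matching back using part 2 of Lemma 10. Since $\nu(G,w)\le\nu(G,w-h)+\sum_vh_v$, each conversion adds $O(\varepsilon'|\varphi|)$ to the error. The total error is $O(\varepsilon\,\mathrm{OPT})$.

There are $O(\ell)$ calls to Proposition 5, each taking $O((\ell/\varepsilon)^{1/2}(\ell\log n)^{3/2})$ passes or rounds. The total is $O(\varepsilon^{-1/2}(\log n)^{3/2}\ell^3)$. ∎

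Whether $o(\varepsilon^{-2})$ passes suffice with no dependence on $n$ remains open.
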